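\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\ta}{\theta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vep}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\DeclareMathOperator{\artanh}{artanh}

\title[The Ising model in large genus]{The KP hierarchy, the Ising model, and triangulations of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The KP hierarchy gives a recurrence for triangulations by size and genus, from which their number is known asymptotically when the genus is proportional to the size. We solve the ferromagnetic Ising model on random triangulations in this regime. Our main result is an explicit formula for the free energy, at every temperature, in every magnetic field, and for every ratio $\ta\in(0,\frac12)$ of genus to size. We deduce that spontaneous magnetization appears at an explicit critical temperature. As $\ta$ increases, this moves monotonically from the value found by Boulatov and Kazakov on the sphere to the value for the cubic tree. For every $\ta$ the equation of state has the mean field form, so the critical exponents differ from those on the sphere. We also prove that the random triangulation, with its spins, has a local limit. The proofs rest on a method for extracting large genus asymptotics from difference equations with terms of both signs. The KP equation supplies compactness, and Griffiths' inequality selects the growth rate.
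\end{abstract}

\maketitle

\section{Introduction and background}

\subsection{The Ising model on triangulations}

A \emph{triangulation} of size $n$ is a connected oriented surface obtained by gluing the sides of $2n$ triangles in pairs. Loops and multiple edges are allowed, and one oriented edge is distinguished as the root. If the genus is $g$, there are $f=n+2-2g$ vertices. An \emph{Ising configuration} gives each triangle a spin $\pm1$, and an edge is \emph{monochromatic} if the spins on its two sides agree. The subject of this paper is the partition function
\begin{equation}\label{Zdef}
Z_{n,g}(\nu,h)=\sum \nu^{\#\{\text{monochromatic edges}\}}\,e^{h\,(\text{sum of the spins})},
\end{equation}
where the sum is over all triangulations of size $n$ and genus $g$, and all their Ising configurations. The summands, divided by $Z_{n,g}$, define the \emph{random Ising triangulation}. We take $\nu>1$, which is the ferromagnetic case, and by symmetry we may take $h\ge0$.

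Without spins, much is known. Goulden and Jackson~\cite{gj} proved that the generating series for hypermaps satisfies the KP hierarchy, and deduced a quadratic recurrence for triangulations. This determined the asymptotics in fixed genus~\cite{bgr}. Budzinski and Louf~\cite{bl} then used it in the regime $g/n\to\ta\in[0,\frac12)$. They counted triangulations up to a factor $e^{o(n)}$, and proved local convergence to the hyperbolic triangulations of Curien~\cite{cu}. Recent work in this regime includes~\cite{l1,l2}.

With spins, the model was solved on the sphere by Kazakov~\cite{ka} and by Boulatov and Kazakov~\cite{bk}, who found a transition at $\nu=1+2\sqrt7$. Combinatorial solutions are given in~\cite{bms,bbm}, and planar local limits in~\cite{ams,ct}. Bousquet-M\'elou, Carrance and Louf~\cite{bcl} extended the method of~\cite{gj} to a partial differential equation that computes $Z_{n,g}$ in all genera. They also derived inequalities intended for the study of genus proportional to size. To our knowledge, the free energy and the phase diagram in that regime have not been determined.

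We determine both, for all $\ta\in(0,\frac12)$. The limit of $\frac1n\log(n^{-2g}Z_{n,g})$ is given by an elementary parametric formula. In zero field there is spontaneous magnetization exactly when $\nu>\nu_c(\ta)$, where the curve $\nu=\nu_c(\ta)$ is
\begin{equation}\label{curve}
\nu=1+2\sqrt{7-6y^2},\qquad
\ta=\frac12-\frac{3(1-y^2)(5-y^2)\artanh y}{2y\,(15-13y^2)},\qquad 0<y<1 .
\end{equation}
This curve joins the critical point $1+2\sqrt7$ of the sphere to the critical point $3$ of the cubic tree. As in~\cite{bl}, our estimate of the partition function is up to a factor $e^{o(n)}$.

The form of the answer is suggested by the physics of matrix models. There, growth in the genus is expected to be governed by an \emph{instanton action}, which is a period attached to a double point of the planar spectral curve~\cite{da,kk,msw}. The function $A$ below is such a period. The difficulties in a proof are that there are three double points to choose from, and that the equations for the generating series have terms of both signs, so that cancellation has to be excluded.

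Section~1.2 contains the background that we need. In Section~2 we derive inequalities from the KP equation, and difference equations from biorthogonal polynomials. Section~3 studies the planar solution of the difference equations. In Section~4 we find the growth rate in the genus (Theorem~\ref{grand}) and deduce our main result, the formula for the free energy (Theorem~\ref{main}). In Section~5 we obtain the critical curve (Theorem~\ref{transition}) and the equation of state (Theorem~\ref{landau}). Local convergence is proved in Section~6 (Theorem~\ref{local}).

\subsection{Maps with spins and the KP hierarchy}

Let
\[
\nu_\pm=\nu e^{\pm2h/3},\qquad \De=\nu^2-1,\qquad
\al=\nu_-^2-2\nu_+,\qquad \be=\nu_+^2-2\nu_-,
\]
and let $\Pi$ be the following matrix, indexed by $\{+,-\}$:
\[
\Pi=\frac1\De\begin{pmatrix}\nu_+&1\\1&\nu_-\end{pmatrix}
=\begin{pmatrix}\nu_-&-1\\-1&\nu_+\end{pmatrix}^{-1}.
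\]
We consider connected maps in which every half-edge has a spin. An edge with spins $\si,\si'$ has weight $\Pi_{\si\si'}$, and the weight of a map is the product of its edge weights. An \emph{ordinary} vertex has three half-edges of equal spin. A \emph{special} vertex of type $\om$, where $\om$ is a word in $+$ and $-$, has a distinguished half-edge, from which its spins read $\om$ in cyclic order. A \emph{leaf} is a special vertex of degree $1$.

Let $W_{\om_1,\ldots,\om_j}(f,g)$ be the total weight of the maps of genus $g$, with $f$ faces, that have $j$ labelled special vertices of types $\om_1,\ldots,\om_j$, and whose other vertices are ordinary. Throughout, $n$ denotes $f+2g-2$. In a cubic map, the number of $++$ edges minus the number of $--$ edges is $\frac32$ times the sum of the spins. Hence, by duality,
\begin{equation}\label{dual}
W_{+++}(f,g)+W_{---}(f,g)=\De^{-3n}Z_{n,g}.
\end{equation}

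Let $(x,y)$ be a centred Gaussian vector with covariance $\vep\Pi$. For a polynomial $\Phi(x,y)$, define
\[
\langle\Phi\rangle=\sum_{j\ge0}\frac1{j!}\,\bbE\Bigl[\Phi(x,y)\Bigl(\frac{x^3+y^3}{3\vep}\Bigr)^{j}\Bigr]\in\bbR[[\vep]],
\]
and for $N\ge1$ define the formal series
\[
\tau_N=\det\Bigl(\Bigl\langle x^iy^j\exp\sum_{l\ge1}\frac{p_lx^l+q_ly^l}{l}\Bigr\rangle\Bigr)_{0\le i,j<N}.
\]
The next result is classical.

\begin{thm}\label{classical}
Let $F=\log\tau_N$ and $s=\vep N$.
\begin{enumerate}
\item[(i)] Apply to $F$ a product of $j\ge1$ operators, each of the form $l\,\pa/\pa p_l$ or $l\,\pa/\pa q_l$, and set all $p_l$ and $q_l$ to $0$. The result is
\[
\sum_{f,g}W_{\om_1,\ldots,\om_j}(f,g)\,\vep^{2g-2+j}s^f,
\]
where the words corresponding to these operators are $+^l$ and $-^l$.
\item[(ii)] With subscripts denoting derivatives in $p_1,p_2,p_3$,
\begin{equation}\label{KP}
F_{3,1}=F_{2,2}+\tfrac1{12}F_{1,1,1,1}+\tfrac12F_{1,1}^2 .
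\end{equation}
\end{enumerate}
\end{thm}

For (i), $\tau_N$ is proportional to the formal integral over two Hermitian matrices of size $N$~\cite{iz,me}, to which Wick's formula applies (see~\cite{dgz,ey}). For (ii), the Cauchy--Binet formula writes $\tau_N$ as a linear combination of Schur functions whose coefficients are the maximal minors of $(\langle x^iy^j\rangle)_{i\ge0,\,j<N}$. These satisfy the Pl\"ucker relations, so $F$ solves the KP hierarchy (see~\cite[Ch.~10]{mjd} and~\cite[Section~1]{gj}).

We write $c$ and $C$ for positive constants, which may change from line to line and may depend on $\nu$ and $h$. The symbol $\asymp$ denotes equality up to such constants.

\section{Inequalities and difference equations}

\subsection{Inequalities from the KP equation}

Let $z(f,g)=W_+(f,g)$. The maps that it counts have one leaf, $2n+1$ ordinary vertices and $3n+2$ edges. The idea of discarding terms of~\eqref{KP} to obtain inequalities comes from~\cite{bl}; see also~\cite{bcl}.

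\begin{pro}\label{ineq}
For $f\ge1$ and $g\ge0$ with $n\ge0$, the following hold.
\begin{enumerate}
\item[(i)] $W_-(f,g)\le z(f,g)$.
\item[(ii)] $z(f,g)\asymp\De^{-3n}Z_{n,g}$ if $n\ge1$. For nonempty words $\om,\om'$, we have $W_\om\le C_\om z$ and $W_{\om,\om'}\le C_{\om,\om'}(n+1)z$.
\item[(iii)] $(f+1)\,z(f+1,g)\ge c\,(n+1)\,z(f,g)$.
\item[(iv)] $z(f,g+1)\ge c\,(n+1)^2z(f,g)$.
\item[(v)] $\sum(n_1+1)(n_2+1)\,z(f_1,g_1)z(f_2,g_2)\le C(n+1)\,z(f,g)$, where the sum is over $f_1+f_2=f$ and $g_1+g_2=g$, and $n_i=f_i+2g_i-2$.
\end{enumerate}
\end{pro}

\begin{proof}
On a fixed map with one leaf, the weights define a ferromagnetic Ising model on the vertices, with field $\frac h3$ times the degree. By Griffiths' inequality~\cite{gr}, the spin of the leaf has nonnegative mean. This is (i).

Each of the following local operations changes weights by a bounded factor, and forgets boundedly many spins. Deleting a leaf, and then erasing its neighbour, gives a map with a marked side of an edge. This can be reversed, which gives the first statement in (ii), and also
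\[
W_{\si,\si'}\asymp(n+1)z,\qquad W_{+,+,+,+}\ge c\,(n+1)^3z .
\]
Replacing a special vertex by a fixed binary tree that ends in a new leaf preserves $f$ and $g$. This gives the rest of (ii). For (iii), expand one of the $2n+1$ ordinary vertices into a triangular face, and mark that face.

By Theorem~\ref{classical}(i), every term of~\eqref{KP} at $p=q=0$ is a series in $\vep$ and $s$ with nonnegative coefficients. We may compare these coefficients, since the equation holds for all $N$. The coefficient of $\vep^{2g}s^f$ in $F_{3,1}$ is at most $(2n+1)z(f,g)$. In $F_{1,1,1,1}$ it is $W_{+,+,+,+}(f,g-1)$, and in $F_{1,1}$ it is $W_{+,+}(f,g)$. Keeping only the second term on the right of~\eqref{KP} gives (iv), and keeping only the third gives (v).
\end{proof}

\subsection{Difference equations}

Define the following series in $s$ and $\vep^2$:
\begin{gather*}
m^\pm=\sum_{f,g}W_\pm(f,g)\,\vep^{2g}s^f,\qquad
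R=\sum_{f,g}W_{+,-}(f,g)\,\vep^{2g}s^f,\\
a^\pm=\frac{m^\pm(s+\frac\vep2)-m^\pm(s-\frac\vep2)}{\vep},\qquad
U=\nu_--2a^+,\qquad V=\nu_+-2a^- .
\end{gather*}
Let $\cA$ be the operator $\cA\Phi=\frac12\bigl(\Phi(s+\frac\vep2)+\Phi(s-\frac\vep2)\bigr)$. The first three equations below are the usual string equations of the two-matrix model (\textit{cf.}~\cite{bk,dgz}). The fourth will be used to read off the genus.

\begin{pro}\label{string}
We have
\begin{equation}\label{str}
\begin{gathered}
U^2-2V+8\cA(R\,\cA V)=\al,\qquad V^2-2U+8\cA(R\,\cA U)=\be,\\
R\,\bigl(\cA U\cdot\cA V-1+(4\cA^2-2)R\bigr)=s,
\end{gathered}
\end{equation}
and
\begin{equation}\label{euler}
\vep\Bigl(s\pa_s+\vep\pa_\vep-\frac13\Bigr)a^++\frac{\vep\nu_-}6
=H\Bigl(s+\frac\vep2\Bigr)-H\Bigl(s-\frac\vep2\Bigr),
\end{equation}
where, with $V_\pm=V(s\pm\frac\vep2)$,
\[
H=R\Bigl(\frac{V_+^2+V_+V_-+V_-^2}{12}+\frac{(4\cA^2-1)(R\,\cA U)}3+\frac{\al\,\cA V}6+\frac\be{12}\Bigr).
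\]
\end{pro}

\begin{proof}
The determinants $\tau_N$ are nonzero at $p=q=0$, as their Gaussian leading terms show. So there are monic polynomials $P_N(x)$ and $Q_N(y)$ of degree $N$ over $\bbR((\vep))$, with $\langle P_NQ_M\rangle=\varpi_N\de_{NM}$ and $\varpi_N\neq0$. Let $R_N=\varpi_N/\varpi_{N-1}$.

Let $\xi=x-\frac12\nu_-$ and $\eta=y-\frac12\nu_+$. The functional $\langle\cdot\rangle$ is formal integration against a constant multiple of $e^{-S/\vep}$, where
\[
S=\tfrac14(\al\xi+\be\eta)-\xi\eta-\tfrac13(\xi^3+\eta^3).
\]
Integration by parts in $y$ gives
\begin{equation}\label{parts}
\langle\xi P_NQ_M\rangle=\bigl\langle P_N\bigl((\tfrac\be4-\eta^2)Q_M-\vep Q_M'\bigr)\bigr\rangle,
\end{equation}
and there is a symmetric identity in $x$. The cases $M<N$ show that, for some $U_N$ and $V_N$,
\begin{align*}
\xi P_N&=P_{N+1}-\tfrac12U_NP_N+b_NP_{N-1}-R_NR_{N-1}P_{N-2},\\
\eta Q_N&=Q_{N+1}-\tfrac12V_NQ_N+b'_NQ_{N-1}-R_NR_{N-1}Q_{N-2},
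\end{align*}
where $b_N=\frac12R_N(V_N+V_{N-1})$ and $b'_N=\frac12R_N(U_N+U_{N-1})$. Taking the indices in~\eqref{parts} to be $(N,N)$, and then $(N-1,N)$, we obtain
\begin{gather*}
V_N^2-2U_N+4(b'_N+b'_{N+1})=\be,\\
R_N\bigl(\tfrac14(U_N+U_{N-1})(V_N+V_{N-1})-1+R_{N+1}+R_{N-1}\bigr)=\vep N .
\end{gather*}
The symmetric identity gives the companion of the first equation.

Let $t_N=\pa F/\pa p_1$ at $p=q=0$, so that $\vep t_N=m^+(\vep N)$. Differentiating the determinant gives
\[
t_N=\sum_{j<N}\langle xP_jQ_j\rangle/\varpi_j=-[x^{N-1}]P_N .
\]
Hence $U_N=U(\vep N+\frac\vep2)$, and similarly $V_N=V(\vep N+\frac\vep2)$. Orthogonality shows that inserting a factor $1+\de\Phi$ in $\langle\cdot\rangle$ changes $t_N$, to first order, by $\de K(\Phi)$, where
\[
K(\Phi)=\langle\Phi P_NQ_{N-1}\rangle/\varpi_{N-1}.
\]
In particular $R_N=K(y)=R(\vep N)$. The coefficient of each power of $\vep$ is a polynomial in $N$, so~\eqref{str} follows.

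Since $K(1)=0$, we also have $\vep^2\pa_\vep t_N=K(S)$. Now
\[
S=\tfrac13\eta^3+\tfrac\al6\xi+\tfrac\be{12}\eta+\tfrac13\xi\,\pa_\xi S+\tfrac23\eta\,\pa_\eta S .
\]
Integration by parts gives $K(\eta\,\pa_\eta S)=0$ and $K(\xi\,\pa_\xi S)=\vep(t_N-\frac12N\nu_-)$. The recurrences give $K(\eta)=R_N$, $K(\xi)=b_N$ and
\[
K(\eta^3)=R_N\bigl(\tfrac14(V_N^2+V_NV_{N-1}+V_{N-1}^2)+b'_{N-1}+b'_N+b'_{N+1}\bigr).
\]
Therefore $(s\pa_s+\vep\pa_\vep-\frac43)m^++\frac16\nu_-s=H$. The operator $s\pa_s+\vep\pa_\vep$ commutes with the shifts $s\mapsto s\pm\frac\vep2$, and taking the difference of the two shifts gives~\eqref{euler}.
\end{proof}

\section{The planar solution and the action}

\subsection{A cubic polynomial}

For $v\ge u>0$, let $\la_1,\la_2,\la_3$ be the roots of
\[
\la^3-v\la^2+u\la-1,
\]
with $\la_1$ the largest real root. The polynomial equals $u-v$ at $\la=1$, and the product of its roots is $1$. So $\la_1\ge1$, and if $v>u$ then $\la_1>1$ is simple and is the only root in $[1,\infty)$. If $v=u$, the polynomial is $(\la-1)(\la^2-(u-1)\la+1)$. It follows that $\la_1$ is continuous for $v\ge u$, and analytic for $v>u$. Let $\rho=\sqrt{\la_1}$ and $k=\rho\,(v-\rho^2)$, so that
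\begin{equation}\label{uv}
u=k\rho+\rho^{-2},\qquad v=k\rho^{-1}+\rho^2 .
\end{equation}
The linearization of~\eqref{str} will be given by the matrix
\[
L(t)=\begin{pmatrix}u&t^2-1&-tv\\ t^2-1&v&-tu\\ -tv&-tu&uv-1+t^2\end{pmatrix}.
\]
Let $\kappa_i=\la_i(v-\la_i)^2$, so that $\kappa_1=k^2$.

\begin{lem}\label{cubic}
We have $\det L(t)=\prod_i(\kappa_i-t^2)$. If $v>u$ and $k>0$, then:
\begin{enumerate}
\item[(i)] $|\kappa_2|>k^2$ and $|\kappa_3|>k^2$;
\item[(ii)] if $t>0$ and $L(t)e=0$, where $e\ne0$ and $e_1\ge e_2\ge0$, then $t=k$;
\item[(iii)] the kernel of $L(k)$ is spanned by $(\rho,\rho^{-1},1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho_i=\sqrt{\la_i}$ and $k_i=\rho_i(v-\la_i)$. These also satisfy~\eqref{uv}, and substitution shows that $L(k_i)$ annihilates $(\rho_i,\rho_i^{-1},1)$. Now $\det L(t)$ is cubic in $t^2$ with leading coefficient $-1$, and the $\kappa_i$ are distinct for generic $u,v$. This gives the determinant.

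For $\{i,j,l\}=\{1,2,3\}$, we have $v-\la_i=\la_j+\la_l$, and so
\[
\kappa_i=2+\la_j/\la_l+\la_l/\la_j .
\]
Note that $\la_2+\la_3>0$, since $k>0$. If the roots are real, then they are positive, say $\la_1>1>\la_2\ge\la_3$. Then $\la_1/\la_3\ge\la_1/\la_2>\la_2/\la_3\ge1$, because $\la_1\la_3=1/\la_2>\la_2^2$, and (i) follows. Otherwise $\la_{2},\la_3=\rho^{-1}e^{\pm i\phi}$ with $0<\cos\phi<1$. In this case $\kappa_2$ and $\kappa_3$ are not real, and
\[
|\kappa_2|=|\kappa_3|=\rho^3+\rho^{-3}+2\cos\phi>4\cos^2\phi=\kappa_1 .
\]

It follows that if $t>0$ and $L(t)$ is singular, then $t=k_i$ for a positive root $\la_i$. The minor of $L(k_i)$ in rows $2,3$ and columns $1,2$ is
\[
k_i\bigl(v^2-(k_i^2-1)u\bigr)=k_i\la_i^2(1-\la_j^3)(1-\la_l^3)\ne0 .
\]
So the kernel is spanned by $(\rho_i,\rho_i^{-1},1)$, which gives (iii). The inequalities in (ii) force $\la_i\ge1$, and hence $i=1$.
\end{proof}

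\subsection{The planar branch}

At $\vep=0$, equations~\eqref{str} become
\begin{equation}\label{planar}
u^2-2v+8rv=\al,\qquad v^2-2u+8ru=\be,\qquad r(uv-1+2r)=s .
\end{equation}
Their Jacobian with respect to $(u,v,r)$ is $4\det L(2\sqrt r)$. This is nonzero when $v\ge u$ and $k>2\sqrt r$, by Lemma~\ref{cubic}(i), extended to $v=u$ as a weak inequality.

At $s=0$ there is the solution $(u,v,r)=(\nu_-,\nu_+,0)$. It has $k>0$, since the cubic polynomial is positive on $[v,\infty)$ when $uv>1$. Let $[0,s_c)$ be the largest interval on which this solution continues analytically with $k>2\sqrt r$. We call it the \emph{planar branch}. From~\eqref{planar},
\begin{equation}\label{diff}
(v-u)(u+v+2-8r)=\be-\al=(\nu_+-\nu_-)(\nu_++\nu_-+2).
\end{equation}
Thus $v>u$ on the whole branch if $h>0$, while $v=u$ by symmetry if $h=0$. Also $u>0$ by~\eqref{uv}, and $r>0$ for $s>0$. For $0<s<s_c$, define
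\begin{equation}\label{action}
\begin{gathered}
w=\sqrt{k^2-4r},\qquad \ell=\log\frac{k+w}{k-w},\\
B=\frac{(k^2+8r)(\rho^3+\rho^{-3})}6+3rk,\qquad A=wB-s\ell .
\end{gathered}
\end{equation}
Thus $k=2\sqrt r\cosh\frac\ell2$ and $w=2\sqrt r\sinh\frac\ell2$. We call $A$ the \emph{action}. By the implicit function theorem, the condition $s<s_c$ is relatively open in $(s,\nu,h)$ for $h\ge0$, and all these functions are continuous there.

\begin{pro}\label{dA}
As a function of $s$, $\al$ and $\be$, the action satisfies
\begin{equation}\label{dAeq}
dA=-\ell\,ds+\tfrac14w\,(\rho\,d\al+\rho^{-1}d\be).
\end{equation}
Moreover $s_c<\infty$, $A>0$ on $(0,s_c)$, and $A\to0$ as $s\to s_c$.
\end{pro}

\begin{proof}
Let $T=\rho^3+\rho^{-3}$. From~\eqref{uv} and~\eqref{planar}, we obtain $s=r(kT+k^2+2r)$ and
\[
\rho\,d\al+\rho^{-1}d\be=2(kT+8r)\,dk+\tfrac23(k^2+8r)\,dT+8(T+2k)\,dr .
\]
Also $w\,dw=k\,dk-2\,dr$ and $w\,d\ell=2\,dk-k\,dr/r$, so
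\[
B\,dw-s\,d\ell=w\bigl((\tfrac16kT+r)\,dk+(\tfrac23T+k)\,dr\bigr).
\]
Adding $w\,dB-\ell\,ds$ gives~\eqref{dAeq}.

On the branch, $v^2-2v\le v^2-2u\le\be$ and $4r<k^2\le v^3$. So the branch is bounded, and $s_c<\infty$. A limit point at $s_c$ has $r>0$. It also has $k=2\sqrt r$, since otherwise the branch could be continued. Hence $w$, $\ell$ and $A$ tend to $0$. Finally $\pa_sA=-\ell<0$, so $A>0$.
\end{proof}

In zero field, the branch is
\begin{equation}\label{zero}
\begin{gathered}
v=u,\qquad r=\frac{(\nu-u)(\nu+u-2)}{8u},\qquad s=r(u^2-1+2r),\\
\rho=1,\ \ k=u-1\quad(u\le3),\qquad\quad \rho+\rho^{-1}=k=\sqrt{u+1}\quad(u\ge3).
\end{gathered}
\end{equation}
Since $s$ is a function of $u$, the value of $u$ decreases strictly from $\nu$ along the branch. The change of form at $u=3$ will be the phase transition.

\section{Large genus and the main result}

\subsection{A lemma on sequences}

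We shall linearize~\eqref{str} in large genus. This is legitimate only if products of two large factors are negligible, and the inequalities of Section~2 do not show that they are. The following lemma allows us to assume it.

\begin{lem}\label{seq}
Let $A>0$, and let $D_0,D_1,\ldots$ be positive, with $D_M\ge cMD_{M-1}$. Let $\Sigma_M$ be the sum of $D_{i_1}\cdots D_{i_q}$ over all compositions of $M$ into $q=2$ or $3$ positive parts. Suppose that $MD_{M-1}/D_M\to A$ along every subsequence on which $\Sigma_M/D_M\to0$. Then $MD_{M-1}/D_M\to A$.
\end{lem}

\begin{proof}
Let $d_M=D_M/M!$ and $e_M=d_M^{1/M}$. Then
\begin{equation}\label{multi}
\frac{\Sigma_M}{D_M}=\sum\binom M{i_1,\ldots,i_q}^{-1}\frac{d_{i_1}\cdots d_{i_q}}{d_M},
\end{equation}
and the reciprocal multinomial coefficients have sum $O(1/M)$. Suppose that $e_M$ is unbounded. Along the indices with $e_M=\max_{i\le M}e_i$, the sum~\eqref{multi} is $O(1/M)$, while $d_M/d_{M-1}\ge e_M\to\infty$. This contradicts the hypothesis. So $E=\limsup e_M$ satisfies $c\le E<\infty$.

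We claim that, for small $\de>0$, the sum~\eqref{multi} tends to $0$ along
\[
\cG=\{M:e_M\ge(1-\de)E\}.
\]
There are at most $3i$ compositions with largest part $M-i$. Since $d_{M-i}\le c^{-i}d_M$ and $d_j\le C^j$, they contribute at most $(C'i/M)^i$, for some $C'\ge2$. Let $\gamma=1/(2C')$. The total for $i\le\gamma M$ tends to $0$ by dominated convergence. For $\gamma M<i\le\frac23M$, the multinomial coefficient is at least $2^{\gamma M}$. For $M\in\cG$ these terms therefore have total at most
\[
C_\de M^2\,2^{-\gamma M}\Bigl(\frac{1+\de}{1-\de}\Bigr)^M,
\]
which proves the claim. Hence $d_M/d_{M-1}\to1/A$ along $\cG$.

Suppose that $1/A<E$. Choose $E_1$ and $E_2$ with
\[
\max(1/A,(1-\de)E)<E_1<E_2<E .
\]
There is an $M_0$ such that, whenever $M>M_0$ and $e_M\ge E_2$, we have $d_{M-1}\ge d_M/E_1$, and so $e_{M-1}\ge E_2$. Descending from arbitrarily large such $M$ gives $d_{M_0}\ge E_2^ME_1^{M_0-M}$, which is impossible.

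Thus $1/A\ge E$. Let $E_1=(1-\frac\de2)E$. If $M$ is large and $e_M\ge E_1$, then $M+1\in\cG$, because $d_{M+1}\ge cd_M$. So $d_{M+1}\ge E_1d_M$, and $e_{M+1}\ge E_1$. Hence $\cG$ contains all large integers, and the result follows.
\end{proof}

\subsection{Growth in the genus}

We first fix the genus and give each vertex of the triangulation a weight $s$. A subscript $j$ on a series in $\vep$ denotes the coefficient of $\vep^{2j}$, so that $m^+_g(s)=\sum_fz(f,g)s^f$.

\begin{thm}\label{grand}
For $\nu>1$, $h\ge0$ and $0<s<s_c$, we have
\[
m^+_g(s)=(2g)!\,A^{-2g}\,e^{o(g)},\qquad g\to\infty .
\]
\end{thm}

\begin{proof}
Changing the field from $0$ to $h$ changes $z(f,g)$ by a factor $e^{O(h(f+g))}$. Since $A$ is continuous in $(s,h)$, it is enough to consider $h>0$.

By~\eqref{str}, $(U_0,V_0,R_0)$ is the planar branch. The coefficient of $\vep^{2j}$ in~\eqref{str} gives $(U_j,V_j,R_j)$ as the inverse Jacobian matrix applied to polynomials in the earlier coefficients and their derivatives. So all of them are analytic near $[0,s_c)$. The series $a_j^\pm$ and $R_j$ have nonnegative coefficients, so they converge for $|s|<s_c$, by Pringsheim's theorem.

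From now on, all functions are evaluated at one fixed $s\in(0,s_c)$, on which the constants may depend, and $u,v,r,\rho,k,\ell$ denote their values there. Let $Y=(a^+,a^-,R/\sqrt r)$, and let $\pa=\pa_s$.

\smallskip\noindent\emph{Step 1: bounds.}
Parts (iii) and (iv) of Proposition~\ref{ineq} give, for all $i,j\ge0$,
\begin{equation}\label{two}
\pa^{i+1}m_j^+\ge c\,(2j+i+1)\,\pa^im_j^+,\qquad
\pa^{i+2}m_j^+\le C\,\pa^im_{j+1}^+ .
\end{equation}
Since $a_j^+=\sum_l\pa^{2l+1}m^+_{j-l}/(4^l(2l+1)!)$, the second inequality gives $\pa^ia_j^+\asymp\pa^{i+1}m_j^+$. Parts (i)--(iii) of the same proposition give
\[
0\le\pa^ia_j^-\le\pa^ia_j^+,\qquad 0\le\pa^iR_j\le C\,\pa^{i+1}m_j^+ .
\]
(The one term of $R$ that they do not cover is $s/\De$, and $\pa m_0^+$ has a positive term in $s$.) Define
\[
D_{2j}=a_j^+,\qquad D_{2j+1}=\ell^{-1}\pa a_j^+ .
\]
Then~\eqref{two} gives
\begin{equation}\label{bounds}
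D_M\ge cMD_{M-1},\qquad |\pa^iY_j|\le C^{i+1}D_{2j+i}.
\end{equation}
We shall check the hypothesis of Lemma~\ref{seq}. Let $M\to\infty$ along a subsequence on which $\Sigma_M/D_M\to0$. After passing to a further subsequence, we may assume that $M$ has fixed parity, and that
\[
\mathbf y_i=\lim D_M^{-1}\,\pa^iY_{(M-i)/2}
\]
exists for each $i\ge0$ of that parity. Let $\mathbf y_i=0$ for the other $i$. Then $|\mathbf y_i|\le C^{i+1}$. The entries of $\mathbf y_i$ are nonnegative, and the first is at least the second. For the $i\in\{0,1\}$ with the parity of $M$, the first entry is $\ell^i$.

\smallskip\noindent\emph{Step 2: linearization.}
Let $\Phi$ be a polynomial of degree at most $3$, with constant coefficients, in the entries of finitely many shifts $Y(s+\frac12j\vep)$. Define its \emph{symbol} $\widehat\Phi(\zeta)=\sum_l\widehat\Phi_l\zeta^l$ by linearizing $\Phi$ at $Y_0$, and then replacing the shift by $\frac12j\vep$ with the factor $e^{j\zeta/2}$. This is a row vector of entire functions. We claim that, for each fixed $i$,
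\begin{equation}\label{lin}
D_M^{-1}\,[\vep^{M-i}]\,\pa^i\Phi\longrightarrow\sum_{l\ge0}\widehat\Phi_l\,\mathbf y_{i+l}.
\end{equation}
By Taylor's formula and~\eqref{bounds}, the coefficient of $\vep^{l}$ in the $i'$th derivative of a shift of $Y$ is $O(D_{l+i'})$, for $i'\le i$. Call $l+i'$ its order. By Leibniz's rule, $[\vep^{M-i}]\pa^i\Phi$ is a sum of products of such coefficients, with orders that add to $M$. The products with at least two positive orders have sum $O(\Sigma_M)$. The other products give the right side of~\eqref{lin}, by dominated convergence in Taylor's formula. This proves the claim.

Up to the factors $-4$, $-4$ and $\sqrt r$, the symbols of the left sides in~\eqref{str} are the rows of
\[
\mathcal L(\zeta)=L\bigl(2\sqrt r\cosh\tfrac\zeta2\bigr).
\]
Let $\widehat Y(\zeta)=\sum_i\mathbf y_i\zeta^{-i-1}$ for large $|\zeta|$. By~\eqref{str} and~\eqref{lin}, the Laurent series of $\mathcal L\widehat Y$ has no negative powers, so it is entire. Hence $\widehat Y$ is a nonzero rational function, vanishing at infinity, whose poles are among the zeros of $\det\mathcal L$.

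\smallskip\noindent\emph{Step 3: location of the poles.}
If $\det\mathcal L(\zeta)=0$, then by Lemma~\ref{cubic}(i),
\[
\cosh\tfrac{|\zeta|}2\ge\bigl|\cosh\tfrac\zeta2\bigr|\ge\cosh\tfrac\ell2 .
\]
So $|\zeta|\ge\ell$, with equality only at the simple zeros $\pm\ell$.

Let $\zeta_0$ be the largest modulus of a pole of $\widehat Y$. By Pringsheim's theorem, $\zeta_0$ is itself a pole. Its leading polar coefficient $e$ satisfies $\mathcal L(\zeta_0)e=0$, and letting $\zeta$ decrease to $\zeta_0$ shows that $e_1\ge e_2\ge0$. So $\zeta_0=\ell$, by Lemma~\ref{cubic}(ii). Thus $\widehat Y$ has only simple poles at $\pm\ell$. By Lemma~\ref{cubic}(iii) and the normalization in Step~1,
\begin{equation}\label{geom}
\mathbf y_i=\ell^{\,i}\,(1,\rho^{-2},\rho^{-1}),\qquad i\equiv M\pmod 2 .
\end{equation}

\smallskip\noindent\emph{Step 4: the ratio.}
On the vector $(\rho,\rho^{-1},1)$ and at $\zeta=\ell$, the symbols of $R$, $R\,\cA V$ and $R\,\cA U$ have the values $\sqrt r$, $\sqrt r\rho^2$ and $\sqrt r\rho^{-2}$, by~\eqref{uv}. So the symbol of $H$ has the value
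\[
\sqrt r\,\Bigl(\frac{v^2}4-\frac{kv}{2\rho}+ru+\frac{k^2-r}{3\rho^2}+\frac{\al\rho^2}6+\frac\be{12}\Bigr).
\]
Substitute~\eqref{planar} and~\eqref{uv} in the parentheses. The terms containing $r$ have sum $r\bigl(3k\rho+\frac43(\rho^4+\rho^{-2})\bigr)$, and the others have sum $\frac16k^2(\rho^4+\rho^{-2})$. So the value is $\sqrt r\rho B$.

Now write $M=2j+1+i$ with $i\in\{0,1\}$, and apply $[\vep^{M-i}]\pa^i$ to~\eqref{euler}. The left side becomes
\[
s\,\pa^{i+1}a_j^++(M-\tfrac43)\,\ell^{\,i}D_{M-1},
\]
and $D_M^{-1}\pa^{i+1}a_j^+\to\ell^{\,i+1}$ by~\eqref{geom}. The right side of~\eqref{euler} has the odd symbol $2\sinh(\zeta/2)\widehat H(\zeta)$. By~\eqref{lin} and~\eqref{geom}, its coefficient divided by $D_M$ tends to
\[
\ell^{\,i}\cdot2\sinh(\ell/2)\sqrt rB=\ell^{\,i}wB .
\]
Hence $MD_{M-1}/D_M\to wB-s\ell=A$.

This limit does not depend on the further subsequence, so Lemma~\ref{seq} applies. It gives $\pa m_g^+\asymp D_{2g}=(2g)!\,A^{-2g}e^{o(g)}$. Finally, for $s'<s$,
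\[
(s-s')\,\pa m_g^+(s')\le m_g^+(s)\le s\,\pa m_g^+(s),
\]
and the result follows from the continuity of $A$.
\end{proof}

\subsection{The free energy}

We now fix the size as well as the genus, to obtain our main result. Recall that $\rho$, $w$, $\ell$, $B$ and $A$ are defined on the planar branch by~\eqref{uv}, \eqref{planar} and~\eqref{action}.

\begin{thm}\label{main}
Let $\nu>1$, $h\ge0$ and $0<\ta<\frac12$. There is a unique $s\in(0,s_c)$ such that
\begin{equation}\label{theta}
1-2\ta=\frac{s\ell}{wB}.
\end{equation}
If $n\to\infty$ and $g/n\to\ta$, then $Z_{n,g}(\nu,h)=n^{2g}\exp\bigl(n\varphi+o(n)\bigr)$, where, for this $s$,
\[
\varphi=3\log(\nu^2-1)+2\ta\log\frac{2\ta}{eA}-(1-2\ta)\log s .
\]
For $h>0$, the average of the $2n$ spins converges in probability to
\begin{equation}\label{mag}
\mu=\frac{\rho\,(\nu_-^2+\nu_+)-\rho^{-1}(\nu_+^2+\nu_-)}{6B}.
\end{equation}
\end{thm}

\begin{proof}
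By Theorem~\ref{grand}, $-\log A$ is a limit of convex functions of $\log s$. So its derivative $s\ell/A$ is nondecreasing. This derivative tends to $0$ with $s$, and it is unbounded because $A\to0$ at $s_c$. It is analytic on $(0,s_c)$, except at the one point where $h=0$ and $u=3$, if that occurs. Each interval of analyticity has $0$ or $s_c$ as an endpoint, so the derivative is not constant on it. Hence $s\ell/A$ increases strictly from $0$ to $\infty$. Equation~\eqref{theta} is equivalent to $s\ell/A=(1-2\ta)/(2\ta)$, so it has a unique solution $s$. This depends continuously on $(\ta,\nu,h)$.

The upper bound on $Z_{n,g}$ follows from $z(f,g)\le s^{-f}m_g^+(s)$ and Proposition~\ref{ineq}(ii). For the lower bound, take $s'<s$, and choose a random integer $f'$ with probability proportional to $z(f',g)s'^{f'}$. By Theorem~\ref{grand} and Chernoff's bound, $f'/2g$ converges in probability to the value of $s\ell/A$ at $s'$. Given $\de>0$, take $s'$ close enough to $s$. For large $g$, there is then an $f'\in[f-\de g,f]$ with
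\[
z(f',g)\,s'^{f'}\ge m_g^+(s')/(2f).
\]
Proposition~\ref{ineq}(iii) gives $z(f,g)\ge c^{f-f'}z(f',g)$. Letting $\de\to0$ and $s'\to s$ gives the lower bound.

The chosen $s$ is the unique minimizer of the expression for $\varphi$. So $\varphi$ is continuously differentiable in $\nu$ and $h\ge0$, one-sidedly at $h=0$, and its derivatives may be computed with $s$ fixed. Since $\log Z_{n,g}$ is convex in $h$, Chernoff's bound shows that for $h>0$ the average spin tends to
\[
\tfrac12\pa_h\varphi=-\ta\,\pa_hA/A=-\pa_hA/(2wB).
\]
This is~\eqref{mag}, by~\eqref{dAeq}, because $\pa_h\al=-\frac43(\nu_-^2+\nu_+)$ and $\pa_h\be=\frac43(\nu_+^2+\nu_-)$.
\end{proof}

For example, let $h=0$ and $\nu\to1$, so that the spins become independent. With $x=r/k^2$, equation~\eqref{theta} becomes
\[
1-2\ta=\frac{6x}{(1+8x)\sqrt{1-4x}}\log\frac{1+\sqrt{1-4x}}{1-\sqrt{1-4x}},
\]
which is the relation found in~\cite{bl} for triangulations without spins.

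\section{The phase transition}

\subsection{The critical curve}

The \emph{spontaneous magnetization} is $\mu_*=\lim_{h\downarrow0}\mu$. As a consequence of Theorem~\ref{main}, we now find when it is positive.

\begin{thm}\label{transition}
Equations~\eqref{curve} define a decreasing analytic bijection $\ta\mapsto\nu_c(\ta)$ from $(0,\frac12)$ to $(3,1+2\sqrt7)$. If $\nu\le\nu_c(\ta)$, then $\mu_*=0$. If $\nu>\nu_c(\ta)$, then
\[
\mu_*=\frac{\nu(\nu+1)}{(u-2)(u+1+8r)+18r}\sqrt{\frac{u-3}{u+1}}>0,
\]
where $u$ and $r$ are determined by~\eqref{zero} and~\eqref{theta}.
\end{thm}

\begin{proof}
By~\eqref{mag}, we have $\mu_*=\nu(\nu+1)(\rho-\rho^{-1})/(6B)$. This is $0$ for $u\le3$. For $u>3$ it has the stated value, since then $\rho-\rho^{-1}=\sqrt{u-3}$ and $\rho^3+\rho^{-3}=k(u-2)$. It remains to decide when $u>3$. Both $u$ and $\ta$ decrease along the branch.

If $\nu\le3$, then $u<3$ for all $s>0$. For $u\ge3$, the condition $k^2>4r$ is equivalent to $3u^2>\nu^2-2\nu$. So if $\nu\ge1+2\sqrt7$, then $u>3$ on the whole branch, while if $3<\nu<1+2\sqrt7$, then the branch passes through $u=3$. At that point, define $y\in(0,1)$ by $1-y^2=r=(\nu-3)(\nu+1)/24$. Then
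\[
k=2,\qquad w=2y,\qquad \ell=2\artanh y,\qquad s=2r(4+r),\qquad B=\tfrac23(2+13r),
\]
and~\eqref{theta} becomes~\eqref{curve}. Expanding $\artanh y$, we obtain
\begin{equation}\label{series}
2\ta\,(15-13y^2)=\sum_{j\ge3}\frac{48(j-2)}{(2j+1)(2j-1)(2j-3)}\,y^{2j}.
\end{equation}
So on this curve $d\ta/dy>0$, and $\ta$ increases from $0$ to $\frac12$ while $\nu$ decreases. The result follows.
\end{proof}

For example, as $\ta\to\frac12$ we have $r\to0$ and $u\to\nu$. For $\nu>3$, the limit of $\mu_*$ is $\frac\nu{\nu-2}\sqrt{\frac{\nu-3}{\nu+1}}$, which is the spontaneous magnetization of the cubic tree. At the other end of the curve, \eqref{series} gives $\ta\sim\frac8{525}y^6$. So a small density $\ta$ of handles moves the critical point by an amount of order $\ta^{1/3}$.

\subsection{The equation of state}

On the sphere, the critical magnetization is of order $h^{1/5}$, and the susceptibility has exponent $2$~\cite{bk}. The next result shows that any positive density of handles changes both exponents.

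\begin{thm}\label{landau}
Fix $\ta\in(0,\frac12)$, and let $\nu_c=\nu_c(\ta)$. There are $c_1,c_2>0$ such that, as $\nu\to\nu_c$ and $h\downarrow0$,
\[
h=\mu\,\Bigl(c_1(\nu_c-\nu)+c_2\mu^2+O\bigl((\nu-\nu_c)^2+\mu^4\bigr)\Bigr).
\]
In particular, $\mu_*\sim\sqrt{c_1(\nu-\nu_c)/c_2}$ as $\nu\downarrow\nu_c$, and $\mu\sim(h/c_2)^{1/3}$ at $\nu=\nu_c$. The susceptibility $\lim_{h\downarrow0}\mu/h$ is asymptotic to $1/(c_1(\nu_c-\nu))$ as $\nu\uparrow\nu_c$.
\end{thm}

\begin{proof}
We first show that, for $h=0$ and $\nu=\nu_c$, both one-sided derivatives of $\ta$ with respect to $u$ are positive at $u=3$. At this point,
\[
\frac{du}{dr}=-\frac6{1+2r},\qquad \frac{ds}{dr}=\frac{8y^4}{1+2r}.
\]
Also $\pa_s\log(s\ell/A)=1/(2\ta s)+\pa_s\ell/\ell$, so it is enough to show that $-2\ta s\,\pa_s\ell<\ell$. The derivative $dk/du$ is $1$ on the side $u<3$, and $\frac14$ on the side $u>3$. Using $w\,d\ell=2\,dk-k\,dr/r$, we find on both sides that
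\[
-2\ta s\,\pa_s\ell\le\frac{\ta\,(4+r)(1+8r)}{2y^5}\le\frac{3\ta\,(2+13r)}{2y^5}.
\]
The coefficient of $y^{2j}$ in~\eqref{series} is less than $2/(2j-5)$. So $\ta(2+13r)<y^5\artanh y=\frac12y^5\ell$, which gives the required inequality.

Let $\psi=\log\rho$ and $t=\rho+\rho^{-1}-k$. Near the critical point, $\al$ and $\be$ are analytic functions of $(\psi,t,r)$, by~\eqref{uv} and~\eqref{planar}. So are $\nu$ and $h$, since $\pa(\al,\be)/\pa(\nu_-,\nu_+)=4\De\neq0$. The same is true of $\mu$, and of the value $\Theta$ of $\ta$ defined by~\eqref{theta}. Changing the sign of $\psi$ interchanges $u$ and $v$, so $\nu$ and $\Theta$ are even in $\psi$, while $h$ and $\mu$ are odd. Since $\pa\nu/\pa r\ne0$, we may use $(\psi,t,\nu)$ as coordinates.

Now $v-u=2t\sinh\psi$, and $r<1$. So~\eqref{diff} shows that $h$ is $\psi t$ times a positive analytic function. Then~\eqref{mag} shows that $\mu$ is $\psi$ times a positive analytic function. Both of these positive functions are even in $\psi$.

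Regard $\Theta$ as a function of $(\psi^2,t,\nu)$. For $\psi=0$ we have $u=3-t$, and for $t=0$ we have $u=3+4\sinh^2\psi$. So the first paragraph shows that $\pa\Theta/\pa t<0<\pa\Theta/\pa(\psi^2)$ at the critical point. Also $\pa\Theta/\pa\nu<0$ there, by~\eqref{series}. Solving $\Theta=\ta$ for $t$ gives
\[
t=c(\nu_c-\nu)+c'\psi^2+O\bigl((\nu-\nu_c)^2+\psi^4\bigr),\qquad c,c'>0,
\]
and the result follows.
\end{proof}

\section{The local limit}

In this section we fix $\ta$, $\nu$ and $h\ge0$, and let $s$ be given by~\eqref{theta}. Limits are taken along an arbitrary sequence with $n\to\infty$ and $g/n\to\ta$.

\subsection{Ratios of partition functions}

Theorem~\ref{main} is an estimate up to a factor $e^{o(n)}$. We first show that it implies convergence of ratios.

\begin{lem}\label{ratio}
We have $z(f-1,g)/z(f,g)\to s$.
\end{lem}

\begin{proof}
In a map with one leaf, let $X$ be the number of faces of degree $2$ that are bounded by two edges joining two ordinary vertices of equal spin. These faces are vertex-disjoint. A map with some of them marked is obtained uniquely from a map with one leaf, by inserting a chain of marked faces in each edge. Hence, for small $|\de|$, inserting the factor $(1+\de)^X$ in $m_g^+(s)$ has the effect of replacing $\Pi^{-1}$ by $\Pi^{-1}-\de s\operatorname{diag}(\Pi_{++}^2,\Pi_{--}^2)$. That is, it moves $(\nu_-,\nu_+)$ by $-\de s$ times the vector
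\[
\cD=\Pi_{++}^2\,\pa_{\nu_-}+\Pi_{--}^2\,\pa_{\nu_+} .
\]
This move preserves the condition $h=0$, if it holds.

Let $\chi=\cD A/A$, and choose a map counted by $m_g^+(s)$ with probability proportional to its weight. By Theorem~\ref{grand} and Chernoff's bound, any fixed deviation of $X/2g$ from $s\chi$ has exponentially small probability. By Theorem~\ref{main}, the map has exactly $f$ faces with probability $e^{-o(n)}$. So the conditional mean $\bbE_f[X]$ satisfies $\bbE_f[X]/2g\to s\chi$.

On the other hand, taking the coefficient of $\de s^f$ gives
\[
z(f,g)\,\bbE_f[X]=-\cD z(f-1,g).
\]
After multiplication by a power of $\De$, the function $z$ is log-convex in $(\log\nu_-,\log\nu_+)$. So Theorem~\ref{main} may be differentiated, and gives
\[
-\cD\log z(f-1,g)/2g\to\chi .
\]
Finally $\chi>0$, since every entry of $-\cD\Pi$ is positive. The result follows.
\end{proof}

For the empty word, let $W_\emptyset(f,g)$ be $1$ if $(f,g)=(1,0)$, and $0$ otherwise. Let $W_{\om,\om'}=0$ if either word is empty. Contracting the distinguished edge gives Tutte's equation
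\begin{equation}\label{tutte}
W_{\si\om}=\sum_{\si'}\Pi_{\si\si'}\Bigl(W_{\si'\si'\om}+\sum_{\om=\om'\si'\om''}\bigl(W_{\om'}*W_{\om''}+W_{\om',\om''}(f,g-1)\bigr)\Bigr).
\end{equation}
Here $*$ is convolution, and omitted arguments are $(f,g)$. Let $W^0_\om=\sum_fW_\om(f,0)s^f$, which converges since $s<s_c$.

\begin{pro}\label{words}
For every word $\om$, the ratio $W_\om(f,g)/(\De^{-3n}Z_{n,g})$ has a finite limit $\gamma_\om$. These limits satisfy $\gamma_\emptyset=0$ and
\begin{equation}\label{limtutte}
\gamma_{\si\om}=\sum_{\si'}\Pi_{\si\si'}\Bigl(\gamma_{\si'\si'\om}+\sum_{\om=\om'\si'\om''}\bigl(W^0_{\om'}\gamma_{\om''}+\gamma_{\om'}W^0_{\om''}\bigr)\Bigr).
\end{equation}
A cyclically invariant solution of~\eqref{limtutte} with $\gamma_\emptyset=0$ is determined by its values on words of length $2$.
\end{pro}

\begin{proof}
We begin with the errors in passing from~\eqref{tutte} to~\eqref{limtutte}. By Proposition~\ref{ineq}(ii) and (iv), the last term of~\eqref{tutte} is $O(z(f,g)/n)$. By (ii) and (v), the terms of the convolution with $\min(n_1,n_2)>J$ have sum $O(z(f,g)/J)$. By (iii) and (iv), a term with one fixed factor of positive genus is $O(z(f,g)/n^2)$. So, if the limits exist for $\om'$ and $\om''$, then Lemma~\ref{ratio} shows that the normalized convolution tends to $W^0_{\om'}\gamma_{\om''}+\gamma_{\om'}W^0_{\om''}$. Here we use the existence of $\gamma_+>0$, which is proved next.

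By convexity and the differentiability of $\varphi$, the expected proportions of $++$, $--$ and bichromatic edges converge. (For $h=0$, use only the derivative in $\nu$, and symmetry.) Erasing a special vertex of degree $2$ expresses the normalized $W_{\si\si'}$ linearly in these proportions. So the limits exist for words of length $2$. They exist for length $1$ by~\eqref{tutte} with $\om$ empty, and $\gamma_+>0$ by Proposition~\ref{ineq}(ii).

We continue by induction on the length. Multiplying~\eqref{tutte} by $\Pi^{-1}$ expresses
\[
\nu_-W_{+\om}-W_{-\om}-W_{++\om}\qquad\text{and}\qquad\nu_+W_{-\om}-W_{+\om}-W_{--\om}
\]
in terms of words shorter than $\om$. This deals with every word of length at least $3$ that has two cyclically adjacent equal letters. Now subtract the first of these identities for $\om=\om_0{+}$ from the one for $\om={+}\om_0$. By cyclic invariance, the result expresses $W_{+-\om_0}-W_{-+\om_0}$ in terms of shorter words. This deals with the alternating words. The same induction, applied to~\eqref{limtutte}, proves the last statement.
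\end{proof}

\subsection{Convergence}

We say that random Ising triangulations \emph{converge locally} if, for every radius, the ball about the root, with its spins, converges in law. The proof uses the peeling exploration of Angel~\cite{an}, in the form given by Budd~\cite{bu}.

\begin{thm}\label{local}
Let $\nu>1$, $h\in\bbR$ and $g/n\to\ta\in(0,\frac12)$. The random Ising triangulation converges locally to a law $\bbP_{\ta,\nu,h}$ on infinite, one-ended, planar Ising triangulations with finite degrees. The limits $\bbP^\pm_{\ta,\nu}=\lim_{h\to0\pm}\bbP_{\ta,\nu,h}$ exist, and
\[
\bbP_{\ta,\nu,0}=\tfrac12\bigl(\bbP^+_{\ta,\nu}+\bbP^-_{\ta,\nu}\bigr).
\]
The laws $\bbP^+_{\ta,\nu}$ and $\bbP^-_{\ta,\nu}$ are distinct if and only if $\nu>\nu_c(\ta)$.
\end{thm}

\begin{proof}
Let $h\ge0$. Starting from the root triangle, we maintain a planar explored region with one hole. The spins along the hole form a word $\om$. At each step, choose a side of the hole and reveal what it is glued to. If this is a new triangle, add the triangle. If it is another side of the hole, and the gluing separates a planar piece from the rest, add that piece. In all other cases, stop.

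Consider an outcome of finitely many steps, without a stop, that has boundary word $\om$ and $j$ inner vertices, and in which the glued edges have weights with product $x$. By~\eqref{dual}, Lemma~\ref{ratio} and Proposition~\ref{words}, its probability is
\[
\frac{x\,W_\om(f-j,g)}{\De^{-3n}Z_{n,g}}\longrightarrow x\,s^j\gamma_\om .
\]
We have $\gamma_{+++}+\gamma_{---}=1$. By~\eqref{limtutte}, these limits therefore have sum $1$ for each number of steps. So the exploration converges in law to one that never stops, and whose hole never closes.

For nonempty $\om$, replace three consecutive half-edges of a special vertex by one half-edge and a tree with two ordinary vertices. This shows that $\gamma_{\si\si'\om}\le C\gamma_\om$, with $C$ independent of $\om$. Thus, if the hole has at least three sides, a step at a side incident with a given vertex completes that vertex with probability at least $c$. If the hole has at most two sides, the next step adds a triangle.

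Now always choose a side incident with an oldest vertex of the hole. Almost surely, every vertex is completed after finitely many steps. So every ball is finite and is eventually revealed, and this gives local convergence. The limit is an increasing union of planar regions with one hole, so it is planar and one-ended.

The induction in Proposition~\ref{words} expresses each $\gamma_\om$ in terms of the edge proportions, the entries of $\Pi$, and the series $W^0$. All of these have limits as $h\downarrow0$. Hence so does $\gamma_\om$, and the limits again satisfy~\eqref{limtutte} and the bound above. This gives $\bbP^+_{\ta,\nu}$, and reversing the spins gives $\bbP^-_{\ta,\nu}$.

Since $\pa_\nu\varphi$ is continuous at $h=0$, the average of these two laws has the same edge proportions as $\bbP_{\ta,\nu,0}$. So it equals $\bbP_{\ta,\nu,0}$, by the last statement of Proposition~\ref{words}. By the same statement, the two laws coincide exactly when the mean spins $\pm\mu_*$ of their root triangles coincide. The result now follows from Theorem~\ref{transition}.
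\end{proof}

The mean inverse degree of the root vertex is $f/6n$ before the limit is taken, and so it is $(1-2\ta)/6$ under each of these laws. This is less than the flat value $\frac16$, so they are negatively curved in the mean, like the limits without spins in~\cite{bl}.

\end{document}
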